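\documentclass[a4paper,12pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb}
\usepackage[colorlinks]{hyperref}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Coarse embeddings of Schatten classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine when the Schatten class $S^p$ embeds coarsely or uniformly into a noncommutative $L^q$-space, for $1\le p,q<\infty$. This happens exactly when a linear embedding exists, that is, when $p=2$, $p=q$ or $q<p<2$. In particular, the snowflake embedding of $L^p$ into $L^q$ has no noncommutative counterpart. The result follows from a Ribe-type theorem: if $p\neq2$ and $S^p$ embeds coarsely or uniformly into a Banach space $Y$ whose unit sphere embeds uniformly into a Hilbert sphere, then $S^p$ is finitely representable in $Y$. The main tool is a dimension-free inequality, carried from $L^2$ to $L^q$ by the power map, which forces the large increments of an embedding to be almost additive.
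\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

For $1\le p<q<\infty$ there is a map $f:L^p\to L^q$ between the classical Lebesgue spaces such that
\begin{equation}\label{snowflake}
\|f(x)-f(y)\|_{q}=\|x-y\|_{p}^{p/q},\qquad x,y\in L^p.
\end{equation}
This snowflake embedding is due to Mendel and Naor \cite{MN04}. It shows that much of the linear structure of $L^p$ is lost under coarse and uniform embeddings, which control distances only through a pair of moduli. Together with the theory of metric cotype \cite{MN08}, it leads to the classical picture: $L^p$ embeds coarsely, or uniformly, into $L^q$ if and only if
$$
p\le\max\{q,2\}.
$$

These results belong to a long line of work. Ribe \cite{Ribe} showed that uniformly homeomorphic Banach spaces have the same finite-dimensional subspaces up to a constant, and the corresponding statement holds for embeddings that are bi-Lipschitz at large distances \cite{HM,BL}. By \eqref{snowflake}, it fails for coarse embeddings. The spaces that embed into a Hilbert space were characterized by Aharoni, Maurey and Mityagin \cite{AMM} in the uniform category, and by Randrianarivony \cite{Ran}, after \cite{JR}, in the coarse one. For $2<p<q$ the exponent in \eqref{snowflake} is optimal, by the metric $X_p$ inequalities of Naor and Schechtman \cite{NS} in the sharp form of \cite{Naor}. Marrakchi and de la Salle \cite{MdlS} made \eqref{snowflake} equivariant with respect to isometric group actions.

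In this paper we consider the same embedding problem with $L^p$ replaced by the Schatten class $S^p$, and $L^q$ by a noncommutative $L^q$-space. Schatten class versions of the metric embedding questions for $L^p$ were raised in \cite{NS}, and noncommutative $X_p$ inequalities were proved in \cite{CCP}. Such inequalities restrict the exponent of a snowflake embedding, but they do not say whether one exists. We know of two earlier obstructions to coarse and uniform embeddings. For $p\ne2$, the space $S^p$ does not embed into a Hilbert space \cite{AMM,Ran}, and hence not into a commutative $L^q$ with $q\le2$. Metric cotype \cite{MN08} excludes $p>\max\{q,2\}$ when $q>1$. To our knowledge, the range $p<q$ of \eqref{snowflake} has remained open for every $p\neq2$, and so has the existence of a coarse embedding of the trace class into a commutative $L^q$ with $q>2$. There are two difficulties.
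\begin{enumerate}
\item When $p<q$, the diagonal subspace of $S^p$ embeds into $S^q$ by \eqref{snowflake} locally, and every ball of $S^p$ embeds uniformly into $S^q$ by the Mazur map. An obstruction therefore has to use unbounded sets of noncommuting matrices.
\item The lower modulus of a coarse embedding may grow arbitrarily slowly. Blowing the map down, as in the proof of Ribe's theorem, may then produce a constant map.
\end{enumerate}

We solve the problem for all exponents. Theorem~\ref{classification} states that, for $1\le p,q<\infty$, the space $S^p$ embeds coarsely or uniformly into some noncommutative $L^q$-space if and only if
$$
p=2,\qquad\text{or}\qquad p=q,\qquad\text{or}\qquad q<p<2,
$$
which is exactly the range of linear embeddings. Behind this is a general rigidity result, Theorem~\ref{main}. Let $p\ne2$, and let $Y$ be any Banach space whose unit sphere embeds uniformly into the sphere of a Hilbert space. Then
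$$
S^p\text{ embeds coarsely or uniformly into }Y
\ \Longrightarrow\
S^p\text{ is finitely representable in }Y.
$$
It follows that $S^p$ embeds into no Banach lattice of finite cotype, and that the spaces $S^p$, $2<p<\infty$, are pairwise coarsely incomparable. The theorem also shows that no snowflake of $S^p$ embeds bi-Lipschitzly into such a space $Y$, not even into $S^p$ itself.

Our starting point is the estimate for powers of positive operators
\begin{equation}\label{intro-power}
\|A^\alpha-B^\alpha\|_{r}\le C_\alpha\|A-B\|_{\alpha r}\big(\|A\|_{\alpha r}^{\alpha-1}+\|B\|_{\alpha r}^{\alpha-1}\big),\qquad \alpha,r\ge1.
\end{equation}
McDonald, Ruzhansky, Shaimardan and Tulenov \cite{MRST} derive it from a double operator integral and use it to control the nonlinearity of a heat equation on quantum Euclidean spaces. We use it to replace an $L^q$-valued function by an $L^2$-valued one, to which Plancherel's theorem applies. The underlying continuity of the noncommutative Mazur map is due to Raynaud \cite{Raynaud} and Ricard \cite{Ricard}, and the transfer of Poincar\'e inequalities by Mazur maps goes back to \cite{Matousek,Ozawa,BFGM}.

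The new step is to apply the power map to the increment
$$
D_z=f(y+\Theta z)-f(y)
$$
of an embedding $f$. We regard $D_z$ as a function of two variables, the base point $y$ and a random linear embedding $\Theta$ of $S^p_k$ into a much larger matrix space. It changes by a bounded amount when $y$ makes a random step of norm about one, and also when $\Theta$ is slightly perturbed. For $p\neq2$ the first step can be made much longer than $\Theta z'$ in the Hilbert--Schmidt norm, however large $\|z'\|_p$ is. Theorem~\ref{transference} converts these facts into the inequality
\begin{equation}\label{intro-additive}
\|D_{z+z'}-D_z-D_{z'}\|_{L^2(Y)}\le C_\eps+\eps\|D_z\|_{L^2(Y)},\qquad\eps>0,
\end{equation}
whose right-hand side does not depend on $z'$. Thus an increment that is large at one scale grows linearly at all larger scales, and the blow-down of $f$ is a non-trivial linear map. Averaging over the base point is familiar from \cite{AMM,JR}. The interplay between translations and linear symmetries resembles the proof of relative property (T) for semidirect products (see \cite{Burger}).

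Our classification concerns the class of all noncommutative $L^q$-spaces. When $q<p<2$, we do not decide whether $S^p$ embeds coarsely into the particular space $S^q$.

\section{Preliminaries}

\subsection{Schatten classes and noncommutative $L^q$-spaces}\label{sec:nc}
All Banach spaces are regarded as real spaces unless stated otherwise. We denote by $S^p_n$ the space of real $n\times n$ matrices with the norm $\|x\|_p=(\operatorname{tr}(x^{T}x)^{p/2})^{1/p}$, and by $\|x\|_\infty$ the operator norm. We write $\langle x,\xi\rangle=\operatorname{tr}(x^T\xi)$. Padding with zeros gives $S^p_n\subset S^p_{n+1}$, and $S^p$ is the completion of the union. The complex Schatten class contains $S^p$ and embeds into it real-linearly and isometrically, through
$$
x+iy\mapsto 2^{-1/p}\begin{pmatrix}x&-y\\y&x\end{pmatrix}.
$$
Our results therefore apply to both.

A space $X$ is \emph{finitely representable} in $Y$ if, for every $\delta>0$, each finite-dimensional subspace of $X$ is $(1+\delta)$-isomorphic to a subspace of $Y$. In this case $X$ is isometric to a subspace of an ultrapower of $Y$.

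By a \emph{noncommutative $L^q$-space} we mean the space $L^q(\M)$ of an arbitrary von Neumann algebra $\M$ (see \cite{PX}). We need the following results of the linear theory, in which $1\le q<\infty$.
\begin{enumerate}
\item[(L1)] $L^q(\M)$ has type $\min\{q,2\}$ and cotype $\max\{q,2\}$ \cite{PX}.
\item[(L2)] An ultrapower of a noncommutative $L^q$-space is a noncommutative $L^q$-space \cite{Raynaud}.
\item[(L3)] If $q>2$, every closed complex subspace of $L^q(\M)$ either is isomorphic to a Hilbert space or contains a subspace isomorphic to $\ell^q$ \cite{RX}.
\item[(L4)] If $q<p<2$, then $S^p$ is linearly isomorphic to a subspace of some noncommutative $L^q$-space \cite{Junge}.
\end{enumerate}

\subsection{Coarse and uniform embeddings}
For a map $f$ between metric spaces and $t\ge0$, put
\begin{align*}
\omega_f(t)&=\sup\{d(f(x),f(y)):\ d(x,y)\le t\},\\
\rho_f(t)&=\inf\{d(f(x),f(y)):\ d(x,y)\ge t\}.
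\end{align*}

\begin{definition}
The map $f$ is a \emph{coarse embedding} if $\omega_f(t)<\infty$ for all $t$ and $\rho_f(t)\to\infty$ as $t\to\infty$. It is a \emph{uniform embedding} if $\omega_f(t)\to0$ as $t\to0$ and $\rho_f(t)>0$ for all $t>0$.
\end{definition}

If the domain of $f$ is a Banach space, subdividing segments gives
\begin{equation}\label{subadditive}
\omega_f(t)\le(t/r+1)\,\omega_f(r),\qquad t\ge0,\ r>0.
\end{equation}

\subsection{Gaussian estimates}
Let $(\Gamma,\gamma)$ be a finite-dimensional Euclidean space with its standard Gaussian measure, and let $0<\eta<1$. An \emph{$\eta$-correlated pair} is a pair $(g,g')$ with $g'=\eta g+\sqrt{1-\eta^2}\,g''$, where $g$ and $g''$ are independent with law $\gamma$. Then $g'$ has law $\gamma$, and $g-g'$ has the law of $\sqrt{2(1-\eta)}\,g$. Put $P_\eta u(g)=\E[u(g')\,|\,g]$. Nelson's hypercontractivity theorem (see \cite[Chapter 5]{Janson}) states that
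\begin{equation}\label{nelson}
\|P_\eta u\|_{L^{t}(\gamma)}\le\|u\|_{L^2(\gamma)},\qquad t=1+\eta^{-2}.
\end{equation}
Since $P_\eta$ is a positive operator, this holds for vector-valued $u$ as well. A standard consequence is that polynomials $u$ of degree at most two satisfy
\begin{equation}\label{chaos}
\|u\|_{L^s(\gamma)}\le(s-1)\|u\|_{L^2(\gamma)},\qquad s\ge2.
\end{equation}

A \emph{Gaussian matrix} is a matrix with independent standard Gaussian entries. If $G$ is an $n\times k$ Gaussian matrix and $k\le n$, then $\|G\|_\infty$ has mean at most $2\sqrt n$ and variance at most $1$ (see \cite{DS}). Hence
\begin{equation}\label{gauss-norm}
\E\|G\|_\infty^2\le9n,\qquad \mathbb P(\|G\|_\infty>3\sqrt n)\le1/n.
\end{equation}

\section{Power maps on noncommutative $L^q$-spaces}

This section isolates the only property of the target space that we use.

\begin{definition}
A Banach space has a \emph{Hilbertian sphere} if its unit sphere admits a uniform embedding into the unit sphere of a Hilbert space.
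\end{definition}

\begin{thm}[\cite{Raynaud,Ricard}]\label{sphere}
For $1\le q<\infty$, every noncommutative $L^q$-space has a Hilbertian sphere.
\end{thm}

We include a proof for semifinite algebras, which covers the Schatten classes, and refer to the papers just cited for the general case. It rests on two known inequalities.

\begin{lem}\label{power}
Let $(\M,\tau)$ be semifinite, let $1\le r<\infty$ and $\alpha>0$, and let $0\le A,B\in L^{\alpha r}(\M)$.
\begin{enumerate}[{\rm(a)}]
\item If $\alpha\ge1$, then \eqref{intro-power} holds.
\item If $\alpha\le1$, then $\|A^\alpha-B^\alpha\|_r\le\|A-B\|_{\alpha r}^\alpha$.
\end{enumerate}
\end{lem}

Part (b) is the inequality of Birman, Koplienko and Solomyak, in the form proved in \cite{Ando,DD}. Part (a) is \cite[Corollary 4.2]{MRST}; see also \cite{Ricard}. The argument of \cite{MRST} writes, for $\alpha>1$,
$$
\frac{\lambda^\alpha-\mu^\alpha}{\lambda-\mu}=\Big(1+h\big(\log\tfrac\lambda\mu\big)\Big)(\lambda^{\alpha-1}+\mu^{\alpha-1}),\qquad
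h(t)=\frac12\Big(\frac{\tanh\frac{(\alpha-1)t}2}{\tanh\frac t2}-1\Big).
$$
As $h$ is a Schwartz function, Fourier inversion expresses $A^\alpha-B^\alpha$ as an integral, against a finite measure, of contractive images of $A^{\alpha-1}(A-B)+(A-B)B^{\alpha-1}$. H\"older's inequality then gives (a).

\begin{proof}[Proof of Theorem~\ref{sphere} for semifinite $\M$]
The map
$x\mapsto2^{-1/q}\left(\begin{smallmatrix}0&x\\x^*&0\end{smallmatrix}\right)$
is a real-linear isometry into $L^q(M_2(\M))$. It therefore suffices to consider self-adjoint $x$ with $\|x\|_q=1$. Define
$$
\phi(x)=(x_+^{q/2},x_-^{q/2})\in L^2(\M)\oplus_2L^2(\M),\qquad x_\pm=\tfrac12(|x|\pm x).
$$
This is a unit vector. Lemma~\ref{power}(b), H\"older's inequality and the quasi-triangle inequality in $L^{q/2}(\M)$ give
$$
\big\||x|-|y|\big\|_q^2\le\|x(x-y)+(x-y)y\|_{q/2}\le4\|x-y\|_q.
$$
Hence $x\mapsto(x_+,x_-)$ is uniformly continuous, and its inverse is Lipschitz. The map $A\mapsto A^{q/2}$ is a bijection between the positive parts of the unit balls of $L^q(\M)$ and $L^2(\M)$. One of the exponents $q/2$ and $2/q$ is covered by Lemma~\ref{power}(a) and the other by Lemma~\ref{power}(b). This bijection and its inverse are thus uniformly continuous, and $\phi$ is a uniform embedding.
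\end{proof}

The following homogeneous form of the definition can be integrated.

\begin{lem}\label{homogeneous}
Suppose that $Y$ has a Hilbertian sphere. There are a Hilbert space $\cH$ and a continuous map $\Phi:Y\to\cH$ with $\|\Phi(a)\|=\|a\|$ such that, for every $\eps>0$, some constant $M_\eps\ge1$ satisfies
\begin{align}
\|\Phi(a)-\Phi(b)\|&\le M_\eps\|a-b\|+\eps\min\{\|a\|,\|b\|\},\label{Phi1}\\
\|a-b\|&\le M_\eps\|\Phi(a)-\Phi(b)\|+\eps\min\{\|a\|,\|b\|\}\label{Phi2}
\end{align}
for all $a,b\in Y$.
\end{lem}

\begin{proof}
Let $\phi$ be a uniform embedding of the sphere of $Y$ into the sphere of $\cH$. Put $\Phi(0)=0$ and $\Phi(\alpha u)=\alpha\phi(u)$ for $\alpha>0$ and $\|u\|=1$. Both spheres have diameter at most $2$. Given $\eps>0$, there is therefore $M\ge1$ such that, for all unit vectors $u,v$,
$$
\|\phi(u)-\phi(v)\|\le\eps+M\|u-v\|,\qquad\|u-v\|\le\eps+M\|\phi(u)-\phi(v)\|.
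$$
In any normed space, unit vectors $u,v$ and numbers $\alpha\ge\beta\ge0$ satisfy
$$
\|\alpha u-\beta v\|\le(\alpha-\beta)+\beta\|u-v\|\le3\|\alpha u-\beta v\|.
$$
Applying this in $Y$ and in $\cH$, we obtain \eqref{Phi1} and \eqref{Phi2} with $M_\eps=3M$. Continuity follows from \eqref{Phi1}.
\end{proof}

\section{Transference estimate}\label{sec:transference}

Fix a Gaussian space $(\Gamma,\gamma)$, a number $0<\eta<1$, a Borel probability measure $\mu$ on $\R^d$ and a Borel map $v:\Gamma\to\R^d$. Write $\widehat\mu(\xi)=\int e^{i\langle x,\xi\rangle}d\mu(x)$. For a Banach space $Y$ and $H\in L^2(\R^d\times\Gamma;Y)$, denote by $\|H\|$ the norm of $H$ and define three seminorms by
\begin{align*}
\cA(H)^2&=\int_{\R^d}\int_{\R^d}\E\|H(y+x,g)-H(y,g)\|_Y^2\,dy\,d\mu(x),\\
\cB(H)^2&=\int_{\R^d}\E\|H(y,g')-H(y,g)\|_Y^2\,dy,\\
\cC(H)^2&=\int_{\R^d}\E\|H(y+v(g),g)-H(y,g)\|_Y^2\,dy.
\end{align*}
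Here $(g,g')$ is an $\eta$-correlated pair. In $\cA$ the translation is independent of $g$, while in $\cC$ it is determined by $g$. We assume that, for some $\sigma>0$ and all $\xi\in\R^d$,
\begin{align}
\operatorname{Re}\widehat\mu(\xi)&\le(1+\sigma^2|\xi|^2)^{-1/2},\label{hyp1}\\
\|\langle v,\xi\rangle\|_{L^s(\gamma)}&\le\sigma|\xi|,\qquad\text{where } s=\frac{2(1+\eta^2)}{1-\eta^2}.\label{hyp2}
\end{align}
The goal of the section is to bound $\cC$ by $\cA$ and $\cB$.

\begin{thm}\label{transference}
Suppose that $Y$ has a Hilbertian sphere. For every $\eps>0$ there is a constant $K_\eps$, depending only on $Y$ and $\eps$, such that \eqref{hyp1} and \eqref{hyp2} imply
$$
\cC(H)\le K_\eps\big(\cA(H)+\cB(H)\big)+\eps\|H\|,\qquad H\in L^2(\R^d\times\Gamma;Y).
$$
\end{thm}

We first treat Hilbert spaces, where no error term is needed.

\begin{lem}\label{hilbert}
Assume \eqref{hyp1} and \eqref{hyp2}. If $\cH$ is a Hilbert space and $w\in L^2(\R^d\times\Gamma;\cH)$, then $\cC(w)\le3\cA(w)+2\cB(w)$.
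\end{lem}

\begin{proof}
We may assume that $\cH$ is complex. Let $\widehat w(\xi,g)$ be the unitary Fourier transform of $w$ in the first variable, and put
$$
I=\int_{\R^d}\min\{1,\sigma^2|\xi|^2\}\,\|\widehat w(\xi,\cdot)\|^2_{L^2(\gamma;\cH)}\,d\xi.
$$
By concavity, $1-(1+u)^{-1/2}\ge\frac14\min\{1,u\}$ for $u\ge0$. Plancherel's theorem and \eqref{hyp1} therefore give
\begin{equation}\label{A-lower}
\cA(w)^2=2\int_{\R^d}\big(1-\operatorname{Re}\widehat\mu(\xi)\big)\|\widehat w(\xi,\cdot)\|^2_{L^2(\gamma;\cH)}\,d\xi\ge\frac I2.
\end{equation}

Let $P_\eta$ act in the variable $g$. By Jensen's inequality, $\|w-P_\eta w\|\le\cB(w)$. Since $(y,g)\mapsto(y+v(g),g)$ preserves the measure, it follows that
\begin{equation}\label{rough}
\cC(w-P_\eta w)\le2\cB(w).
\end{equation}

It remains to estimate $\cC(P_\eta w)$. The operator $P_\eta$ commutes with the Fourier transform, so
$$
\cC(P_\eta w)^2=\int_{\R^d}\big\|(e^{i\langle v,\xi\rangle}-1)\,P_\eta\widehat w(\xi,\cdot)\big\|^2_{L^2(\gamma;\cH)}\,d\xi.
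$$
With $t=1+\eta^{-2}$ we have $1/s+1/t=1/2$. By H\"older's inequality, \eqref{hyp2} and \eqref{nelson}, the integrand is at most
$$
\|e^{i\langle v,\xi\rangle}-1\|_{L^s(\gamma)}^2\,\|P_\eta\widehat w(\xi,\cdot)\|_{L^t(\gamma;\cH)}^2
\le\min\{4,\sigma^2|\xi|^2\}\,\|\widehat w(\xi,\cdot)\|^2_{L^2(\gamma;\cH)}.
$$
Thus $\cC(P_\eta w)^2\le4I\le8\cA(w)^2$ by \eqref{A-lower}. Together with \eqref{rough}, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{transference}]
Let $\Phi$ be as in Lemma~\ref{homogeneous} and put $w=\Phi\circ H$. By \eqref{Phi2}, \eqref{Phi1} and Minkowski's inequality, for every $\delta>0$,
\begin{gather*}
\cC(H)\le M_{\eps/2}\,\cC(w)+\tfrac\eps2\|H\|,\\
\cA(w)\le M_\delta\,\cA(H)+\delta\|H\|,\qquad
\cB(w)\le M_\delta\,\cB(H)+\delta\|H\|.
\end{gather*}
Combining these with Lemma~\ref{hilbert}, we get
$$
\cC(H)\le3M_{\eps/2}M_\delta\big(\cA(H)+\cB(H)\big)+\big(5\delta M_{\eps/2}+\tfrac\eps2\big)\|H\|.
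$$
The choice $\delta=\eps/(10M_{\eps/2})$ finishes the proof.
\end{proof}

\section{Auxiliary results}

We now prove two statements that prepare for Section~\ref{sec:main}. Lemma~\ref{model} provides the data $\mu$ and $v$ for Theorem~\ref{transference}, and Proposition~\ref{additive} is the precise form of \eqref{intro-additive}. We identify $S^p_N$ with $\R^{N^2}$, so that $|\xi|=\|\xi\|_2$.

\begin{lem}\label{model}
Let $1\le p<\infty$, $p\ne2$, and $k\ge1$. For every sufficiently large $n$ there are an integer $N$, a number $\sigma>0$, a probability measure $\mu$ on $S^p_N$, a Gaussian space $(\Gamma,\gamma)$ and linear maps
$$
\Theta_g:S^p_k\to S^p_N,\qquad g\in\Gamma,
$$
which are polynomials of degree at most two in $g$, with the following properties.
\begin{enumerate}[{\rm(a)}]
\item $(\E\|\Theta_g\|^2)^{1/2}\le9$. With probability at least $1/2$, we have $\|\Theta_gz\|_p\ge\|z\|_p/12$ for all $z\in S^p_k$.
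\item $(\E\|\Theta_g-\Theta_{g'}\|^2)^{1/2}\le26\sqrt{1-\eta}$ for every $\eta$-correlated pair $(g,g')$.
\item The measure $\mu$ satisfies \eqref{hyp1} and $\int\|x\|_p^2\,d\mu(x)\le9$.
\item For all $z\in S^p_k$ and $\xi\in S^p_N$,
$$
\|\langle\Theta_gz,\xi\rangle\|_{L^2(\gamma)}\le k\,n^{-|\frac12-\frac1p|}\,\|z\|_2\,\sigma\|\xi\|_2.
$$
\end{enumerate}
\end{lem}

\begin{proof}
Suppose first that $p>2$, and let $n\ge k$. Let $g=(A,B)$ consist of two independent $n\times k$ Gaussian matrices, and let $G$ be an $n\times n$ Gaussian matrix. Put
$$
N=n,\qquad\sigma=n^{-\frac12-\frac1p},\qquad\mu=\text{the law of }\sigma G,\qquad\Theta_gz=\frac1nAzB^T.
$$
We have $\|\Theta_g\|\le\|A\|_\infty\|B\|_\infty/n$, so \eqref{gauss-norm} gives the first part of (a). By the law of large numbers, $A^TA/n$ and $B^TB/n$ tend in probability to the $k\times k$ identity matrix as $n\to\infty$. This gives the second part. For (b), write
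$$
AzB^T-A'zB'^T=(A-A')zB^T+A'z(B-B')^T.
$$
The pair $(A,A')$ is independent of $(B,B')$, and \eqref{gauss-norm} yields the bound $18\sqrt{2(1-\eta)}$. Property (c) follows from $\widehat\mu(\xi)=e^{-\sigma^2\|\xi\|_2^2/2}$ and $\|G\|_p\le n^{1/p}\|G\|_\infty$. Finally, the products $A_{ia}B_{jb}$ are orthonormal, so
$$
\|\langle\Theta_gz,\xi\rangle\|_{L^2(\gamma)}=n^{-1}\|z\|_2\|\xi\|_2=n^{\frac1p-\frac12}\|z\|_2\,\sigma\|\xi\|_2.
$$
This is (d).

Suppose now that $p<2$. Let $g=G$ be an $n\times n$ Gaussian matrix, and let $a,b$ be independent standard Gaussian vectors in $\R^{kn}$. Put
$$
N=kn,\qquad\sigma=\frac1N,\qquad\mu=\text{the law of }\sigma ab^T,\qquad\Theta_gz=n^{-\frac12-\frac1p}\,z\otimes G.
$$
Since $\|z\otimes G\|_p=\|z\|_p\|G\|_p$, the first part of (a) and property (b) follow from \eqref{gauss-norm}. With probability tending to one, $\|G\|_2\ge n/2$ and $\|G\|_\infty\le3\sqrt n$. On this event
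$$
\|G\|_p^p\ge\|G\|_2^2\,\|G\|_\infty^{p-2}\ge\tfrac1{12}n^{1+\frac p2},
$$
which proves the second part of (a). Next, $\E\|\sigma ab^T\|_p^2=\sigma^2\,\E|a|^2\,\E|b|^2=1$. If $s_1,\dots,s_N$ are the singular values of $\xi$, then integration in $a$ and then in $b$ gives
$$
\widehat\mu(\xi)=\E\,e^{-\sigma^2|\xi b|^2/2}=\prod_{j=1}^N(1+\sigma^2s_j^2)^{-1/2}\le(1+\sigma^2\|\xi\|_2^2)^{-1/2}.
$$
This proves (c). The variance of $\langle z\otimes G,\xi\rangle$ is at most $\|z\|_2^2\|\xi\|_2^2$, by the Cauchy--Schwarz inequality. Since $n^{-\frac12-\frac1p}=k\,n^{\frac12-\frac1p}\sigma$, we obtain (d).
\end{proof}

\begin{prop}\label{additive}
Let $1\le p<\infty$, $p\ne2$. Let $X$ be a Banach space that contains an isometric copy of $S^p_N$ for every $N$, and let $Y$ have a Hilbertian sphere. Put $C_\eps=17K_\eps+1$, with $K_\eps$ from Theorem~\ref{transference}. Let $f:X\to Y$ be any map with $\omega_f(1)\le1$, and let $F\subset S^p_k$ be finite.

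Then there are a probability space, a random variable $\Lambda\ge0$ with $\|\Lambda\|_{L^2}\le9$, and random vectors $D_z\in L^2(Y)$, $z\in S^p_k$, such that
\begin{enumerate}[{\rm(a)}]
\item $\|D_z\|_Y\le\omega_f(\Lambda\|z\|_p)+2$ pointwise, for all $z$;
\item $\|D_z\|_{L^2(Y)}\ge\frac12\rho_f(\|z\|_p/12)-1$ for all $z$;
\item $\|D_{z+z'}-D_z-D_{z'}\|_{L^2(Y)}\le C_\eps+\eps\|D_z\|_{L^2(Y)}$ for all $z,z'\in F$ and all $\eps>0$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose $\eta\in(0,1)$ with $26\sqrt{1-\eta}\,\|z\|_p\le1$ for all $z\in F$, and let $s$ be as in \eqref{hyp2}. Then choose $n$ so large that Lemma~\ref{model} applies and
$$
(s-1)\,k\,n^{-|\frac12-\frac1p|}\|z'\|_2\le1,\qquad z'\in F.
$$
This is possible because $p\neq2$. By \eqref{chaos} and Lemma~\ref{model}(c),(d), the hypotheses \eqref{hyp1} and \eqref{hyp2} hold with $v(g)=\Theta_gz'$, for each $z'\in F$.

We regard $S^p_N$ as a subspace of $X$. Since $f$ need not be measurable, choose a Borel map $\pi:S^p_N\to S^p_N$ with countable range and $\|\pi(x)-x\|_p\le1$, and put $\tilde f=f\circ\pi$. Then $\|\tilde f(x)-f(x)\|\le1$. By \eqref{subadditive}, whenever $\|x-y\|_p=t$,
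\begin{equation}\label{tilde}
\rho_f(t)-2\le\|\tilde f(x)-\tilde f(y)\|\le\omega_f(t)+2\le t+3.
\end{equation}
Let $Q$ be a large cube in $S^p_N$ centred at the origin, and let $\psi=|Q|^{-1/2}\mathbf 1_Q$. Our probability space is $S^p_N\times\Gamma$ with the measure $\psi(y)^2\,dy\,d\gamma(g)$. Define
$$
\Lambda(g)=\|\Theta_g\|,\qquad D_z(y,g)=\tilde f(y+\Theta_gz)-\tilde f(y).
$$
Properties (a) and (b) follow from \eqref{tilde} and Lemma~\ref{model}(a).

To prove (c), fix $z,z'\in F$. We apply Theorem~\ref{transference} with $v(g)=\Theta_gz'$ to
$$
H(y,g)=\psi(y)D_z(y,g),\qquad\text{for which}\qquad\|H\|=\|D_z\|_{L^2(Y)}.
$$
By \eqref{tilde},
$$
\|D_z(y,g')-D_z(y,g)\|\le\|\Theta_{g'}z-\Theta_gz\|_p+3.
$$
Hence $\cB(H)\le4$, by Lemma~\ref{model}(b) and the choice of $\eta$.

For $x\in S^p_N$ we have
\begin{equation}\label{leibniz}
\begin{aligned}
H(y+x,g)-H(y,g)&=\psi(y)\big(D_z(y+x,g)-D_z(y,g)\big)\\
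&\quad+\big(\psi(y+x)-\psi(y)\big)D_z(y+x,g).
\end{aligned}
\end{equation}
The $L^2(dy;Y)$-norm of the last term is at most
$$
\|\psi(\cdot+x)-\psi\|_{L^2}\,\big(\Lambda(g)\|z\|_p+3\big).
$$
The first factor is bounded by $2$ and tends to zero, for each $x$, as $Q$ exhausts $S^p_N$. The second factor belongs to $L^2(\gamma)$. By dominated convergence we may fix $Q$ so large that the last term of \eqref{leibniz} contributes at most $1$ to both $\cA(H)$ and $\cC(H)$, for all of the finitely many pairs $z,z'\in F$.

The difference $D_z(y+x,g)-D_z(y,g)$ is also the difference of two increments of $\tilde f$ in the direction $x$. Its norm is thus at most $2(\|x\|_p+3)$. Lemma~\ref{model}(c) now gives $\cA(H)\le12+1=13$.

Finally, by the linearity of $\Theta_g$,
$$
D_z(y+\Theta_gz',g)-D_z(y,g)=\big(D_{z+z'}-D_z-D_{z'}\big)(y,g).
$$
Using \eqref{leibniz} with $x=\Theta_gz'$ and then Theorem~\ref{transference}, we conclude that
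$$
\|D_{z+z'}-D_z-D_{z'}\|_{L^2(Y)}\le\cC(H)+1\le17K_\eps+\eps\|D_z\|_{L^2(Y)}+1.\qedhere
$$
\end{proof}

\section{Ribe-type results}\label{sec:main}

We come to the main results. The first one requires only a sufficiently large gap between the two moduli of a map, at a single pair of scales.

\begin{thm}\label{main}
Let $Y$ be a Banach space with a Hilbertian sphere. There is a constant $K$, depending only on $Y$, with the following property. Let $1\le p<\infty$, $p\ne2$, and let $X$ be a Banach space that contains an isometric copy of $S^p_N$ for every $N$, for instance $X=S^p$. Suppose that a map $f:X\to Y$ satisfies
\begin{equation}\label{gap}
K\omega_f(r)<\rho_f(R)
\end{equation}
for some $r,R>0$. Then
\begin{enumerate}
\item[(i)] $\displaystyle\limsup_{t\to\infty}\omega_f(t)/t>0$;
\item[(ii)] $S^p$ is finitely representable in $Y$.
\end{enumerate}
\end{thm}

\begin{rem}\label{gap-remark}
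A coarse embedding satisfies \eqref{gap} with $r=1$ and $R$ large. A uniform embedding satisfies it with $R=1$ and $r$ small.
\end{rem}

\begin{thm}\label{classification}
For $1\le p,q<\infty$ the following are equivalent:
\begin{enumerate}
\item[(i)] $S^p$ embeds coarsely into some noncommutative $L^q$-space;
\item[(ii)] $S^p$ embeds uniformly into some noncommutative $L^q$-space;
\item[(iii)] $S^p$ is linearly isomorphic to a subspace of some noncommutative $L^q$-space;
\item[(iv)] $p=2$, or $p=q$, or $q<p<2$.
\end{enumerate}
\end{thm}

\begin{cor}\label{consequences}
Let $1\le p<\infty$, $p\neq2$.
\begin{enumerate}
\item[(i)] $S^p$ admits neither a coarse nor a uniform embedding into a Banach lattice of finite cotype, and in particular into a commutative $L^q$-space with $q<\infty$.
\item[(ii)] For $0<\alpha<1$, the metric space $(S^p,\|x-y\|_p^\alpha)$ admits no bi-Lipschitz embedding into a Banach space with a Hilbertian sphere.
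\item[(iii)] If $p>2$ and $q\in[1,\infty)\setminus\{p\}$, then $S^p$ admits neither a coarse nor a uniform embedding into $S^q$.
\end{enumerate}
\end{cor}

Theorem~\ref{main} is obtained from the next lemma, in which the map $f$ is blown down along the increments of Proposition~\ref{additive}. The limit $D_{mz}/m$ is the one used by Hyers \cite{Hyers} for approximately additive maps.

\begin{lem}\label{linearization}
Let $p$, $X$ and $Y$ be as in Theorem~\ref{main}, and put $K=8C_{1/2}+4$. Suppose that $f:X\to Y$ satisfies $\omega_f(1)\le1$ and $\rho_f(R)\ge K$ for some $R>0$. Put
$$
\ell=\limsup_{t\to\infty}\frac{\omega_f(t)}t,\qquad\kappa=\frac{\rho_f(R)}{192R}.
$$
For every $k\geq1$ there is a sequence of random linear maps $T_m:S^p_k\to Y$ such that
\begin{align}
\limsup_{m\to\infty}\big(\E\|T_m\|^2\big)^{1/2}&\le18\ell,\label{upper}\\
\liminf_{m\to\infty}\big(\E\|T_mz\|^2\big)^{1/2}&\ge\kappa\|z\|_p,\qquad z\in S^p_k.\label{lower}
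\end{align}
\end{lem}

\begin{proof}
Let $\cQ$ be the set of matrices in $S^p_k$ with rational entries, and write it as an increasing union of finite sets $\cQ_m$. Apply Proposition~\ref{additive} to
$$
F_m=\{jz:\ z\in\cQ_m,\ 1\le j\le m\},
$$
and denote the resulting objects by $\Lambda_m$ and $D^m_z$. Norms in $L^2(Y)$ below refer to the $m$-th probability space. Put
$$
L_m(z)=\frac1mD^m_{mz}.
$$
Let $\lambda>\ell$. By \eqref{subadditive} and the definition of $\ell$, there is $c_\lambda$ with $\omega_f(t)\le\lambda t+c_\lambda$ for all $t\ge0$. Proposition~\ref{additive}(a) then gives the pointwise bound
\begin{equation}\label{pointwise}
\|L_m(z)\|_Y\le\lambda\Lambda_m\|z\|_p+\frac{c_\lambda+2}m.
\end{equation}
In particular, $\|L_m(z)\|_{L^2(Y)}$ is bounded in $m$.

If $z,z'\in\cQ$ and $m$ is large, then $mz,mz'\in F_m$. By Proposition~\ref{additive}(c),
$$
\|L_m(z+z')-L_m(z)-L_m(z')\|_{L^2(Y)}\le\frac{C_\eps}m+\eps\|L_m(z)\|_{L^2(Y)}.
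$$
Since $\eps$ is arbitrary, the left-hand side tends to zero. Thus $z\mapsto(L_m(z))_m$ is an additive map from $\cQ$ into the space of bounded sequences modulo null sequences, and so it is $\mathbb Q$-linear. Let $T_m$ be the random linear map that agrees with $L_m$ on the matrix units. We have shown that
\begin{equation}\label{close}
\lim_{m\to\infty}\|T_mz-L_m(z)\|_{L^2(Y)}=0,\qquad z\in\cQ.
\end{equation}

Choose a finite subset $\cN\subset\cQ$ of the unit ball of $S^p_k$ whose convex hull contains the ball of radius $1/2$. By \eqref{pointwise},
$$
\|T_m\|\le2\max_{z\in\cN}\|T_mz\|_Y\le2\lambda\Lambda_m+\frac{2(c_\lambda+2)}m+2\sum_{z\in\cN}\|T_mz-L_m(z)\|_Y.
$$
Taking $L^2$-norms, using \eqref{close} and letting $\lambda\downarrow\ell$, we obtain \eqref{upper}.

Now let $z\in\cQ$ with $12R\le\|z\|_p\le24R$, and let $m$ be so large that $z\in\cQ_m$. We have
$$
D^m_{mz}-mD^m_z=\sum_{j=1}^{m-1}\big(D^m_{z+jz}-D^m_z-D^m_{jz}\big).
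$$
By Proposition~\ref{additive}(c), with $z'=jz$ and $\eps=1/2$, each summand has norm at most $C_{1/2}+\frac12\|D^m_z\|_{L^2(Y)}$. Together with Proposition~\ref{additive}(b) and $\rho_f(R)\ge K$, this gives
$$
\|L_m(z)\|_{L^2(Y)}\ge\frac12\|D^m_z\|_{L^2(Y)}-C_{1/2}\ge\frac{\rho_f(R)}4-\frac12-C_{1/2}\ge\frac{\rho_f(R)}8\ge\kappa\|z\|_p.
$$
By \eqref{close}, inequality \eqref{lower} holds for this $z$. It extends to $\cQ$ by homogeneity, and to $S^p_k$ by density and \eqref{upper}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $K$ be as in Lemma~\ref{linearization}. By \eqref{gap}, $\omega_f(r)$ is finite. It is also non-zero, since otherwise $f$ would be constant and $\rho_f(R)=0$. After replacing $f$ by $f(r\,\cdot)/\omega_f(r)$ and $R$ by $R/r$, we may assume that $\omega_f(1)=1$ and $\rho_f(R)>K$. Then \eqref{upper} and \eqref{lower} give $18\ell\ge\kappa>0$, which is (i).

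For (ii), fix $k$ and a Borel probability measure $\nu$ on the unit sphere of $S^p_k$. By \eqref{lower} and Fatou's lemma,
$$
\liminf_{m\to\infty}\E\int\|T_mz\|^2\,d\nu(z)\ge\kappa^2.
$$
On the other hand, $\ell\le1$ by \eqref{subadditive}, so $\limsup_m\E\|T_m\|^2\le18^2$. For large $m$ we therefore have
$$
\E\Big[\int\|T_mz\|^2\,d\nu(z)-\Big(\frac\kappa{19}\Big)^2\|T_m\|^2\Big]>0.
$$
Some realization $T$ of $T_m$ makes the bracket positive, and such a $T$ is non-zero. After normalization, $\|T\|=1$ and $\int\|Tz\|^2d\nu\ge(\kappa/19)^2$. Since $\kappa$ depends on neither $k$ nor $\nu$, Proposition~\ref{upgrade} in the appendix shows that $S^p$ is finitely representable in $Y$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{classification}]
Assume (iv). If $p=q$, then (iii) is trivial. If $p=2$, independent Gaussian variables span a Hilbert space in $L^q(0,1)$. If $q<p<2$, then (iii) is (L4). Clearly (iii) implies (i) and (ii).

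Assume (i) or (ii), with target $Y=L^q(\M)$, and let $p\ne2$. By Theorem~\ref{sphere}, Theorem~\ref{main} and Remark~\ref{gap-remark}, the space $S^p$ is finitely representable in $Y$. So is its diagonal subspace $\ell^p$. By (L1),
$$
\min\{q,2\}\le p\le\max\{q,2\}.
$$
It remains to exclude $2<p<q$. By (L2), there is a real-linear isometry $J$ from the real space $\ell^p$ into a noncommutative $L^q$-space $Z$. The map
$$
a+ib\mapsto\big(Ja+iJb,\ (Ja)^*+i(Jb)^*\big)
$$
from the complex space $\ell^p$ into $Z\oplus_qZ$ is complex-linear and bounded. It is bounded below, because the adjoint of its second coordinate is $Ja-iJb$. When $2<p<q$, the space $\ell^p$ is not isomorphic to a Hilbert space and has no subspace isomorphic to $\ell^q$. This contradicts (L3), and so (iv) holds.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{consequences}]
(i) Let $f$ be such an embedding into a lattice $Y$ of finite cotype. We may assume that $f$ has separable range. This is automatic for a uniform embedding, and a coarse embedding can be precomposed with a countably valued map at distance at most $1$ from the identity. We may therefore take $Y$ separable and infinite-dimensional. By the theorem of Odell and Schlumprecht \cite{OS} and Chaatit \cite{Chaatit} (see \cite[Chapter 9]{BL}), the unit sphere of such a lattice is uniformly homeomorphic to that of $\ell^2$. Hence $S^p$ is finitely representable in $Y$, by Theorem~\ref{main}.

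We finish with an observation of Pisier \cite{Pisier}. In a lattice of finite cotype, independent random signs satisfy
$$
\E\Big\|\sum_{i,j\le n}\eps_i\eps_j'\,y_{ij}\Big\|\asymp\E\Big\|\sum_{i,j\le n}\eps_{ij}\,y_{ij}\Big\|,
$$
with constants independent of $n$ and of the vectors $y_{ij}$. For the matrix units of $S^p_n$, the left-hand side equals $n$, while the right-hand side is of order $n^{\frac12+\frac1p}$. This is a contradiction, as $p\ne2$.

(ii) Such a map would be a coarse embedding of $S^p$ with $\omega_f(t)=O(t^\alpha)$, contrary to Theorem~\ref{main}(i).

(iii) This is a special case of Theorem~\ref{classification}.
\end{proof}

\begin{rem}
Marrakchi and de la Salle \cite{MdlS} proved that, for $p<q$, every continuous affine isometric action of a topological group on $L^p$ gives rise to one on $L^q$, whose cocycle satisfies $\|b_q(x)\|_q^q=\|b_p(x)\|_p^p$. This statement fails for noncommutative $L^p$-spaces whenever $p\ne2$, even up to constants. Indeed, let the additive group of $S^p$ act on $S^p$ by translations. Then $b_q$ would be a coarse embedding of $S^p$ into a noncommutative $L^q$-space, contrary to Theorem~\ref{classification}.
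\end{rem}

\begin{rem}
Some assumption on $Y$ is needed in Theorem~\ref{main}(i), since every separable metric space embeds bi-Lipschitzly into $c_0$ (see \cite{BL}). We do not know whether, for coarse or uniform embeddings, the conclusion of Theorem~\ref{main}(ii) holds for every Banach space $Y$.
\end{rem}

\appendix
\section{Almost isometric copies of Schatten classes}

The proposition below belongs to the linear theory. It combines two standard devices: concentration of measure, as in Milman's proof of Dvoretzky's theorem, and the approximately self-similar vectors of $\ell^p$ that underlie Krivine's theorem (see \cite{MS} for both). We use concentration in the following form \cite{GM,MS}. If a real function on $SO(n)\times SO(n)$ is $1$-Lipschitz in each variable for the Hilbert--Schmidt distance, then its variance under the Haar measure is at most $C/n$, where $C$ is an absolute constant.

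\begin{prop}\label{upgrade}
Let $1\le p<\infty$, $c>0$, and let $Y$ be a Banach space. Suppose that for every $n$ and every Borel probability measure $\nu$ on the unit sphere of $S^p_n$ there is a linear map $T:S^p_n\to Y$ with
$$
\|T\|\le1,\qquad\int\|Tz\|^2\,d\nu(z)\ge c^2.
$$
Then $S^p$ is finitely representable in $Y$.
\end{prop}

\begin{proof}
Fix $k\ge2$ and $0<\delta<1/10$. Let $h_M=\sum_{i\le M}1/i$, and choose $M$ with $2\log k\le(c\delta)^ph_M$. Consider the unit vector
$$
w=h_M^{-1/p}\operatorname{diag}\big(1,2^{-1/p},\dots,M^{-1/p}\big)\in S^p_M.
$$
We claim that, for every $z\in S^p_k$ with $\|z\|_p=1$, the decreasing sequences of singular values of $z\otimes w$ and of $w$ are at distance at most $c\delta$ in $\ell^p$.

Let $t_1,\dots,t_k$ be the $p$-th powers of the singular values of $z$, so that $\sum_jt_j=1$. Arrange the numbers $t_j/i$, for $j\le k$ and $i\le M$, as $\beta_1\ge\dots\ge\beta_{kM}$. For $\beta>0$, at most $\sum_jt_j/\beta=1/\beta$ of them are greater than or equal to $\beta$. Hence $\beta_l\le1/l$. Since $\sum_l\beta_l=h_M$, we obtain
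$$
\sum_{l\le kM}\Big|\beta_l-\frac{\mathbf 1_{\{l\le M\}}}l\Big|\le\sum_{l\le kM}\Big(\frac1l-\beta_l\Big)+\sum_{M<l\le kM}\frac1l=2(h_{kM}-h_M)\le2\log k.
$$
The claim follows from the inequality $|a^{1/p}-b^{1/p}|^p\le|a-b|$ for $a,b\ge0$.

Let $n>kM$, and let $U,V$ be independent and Haar distributed in $SO(n)$. Take the map $T$ that corresponds to the law $\nu$ of $UwV$, and define a seminorm on $S^p_n$ by
$$
\mathsf N(x)=\big(\E\|T(UxV)\|^2\big)^{1/2}.
$$
Then $\mathsf N(x)\le\|x\|_p$ and $\mathsf N(w)\ge c$. A matrix of rank less than $n$ has a singular value decomposition with both orthogonal factors in $SO(n)$. For such a matrix, $\mathsf N$ depends only on the singular values. The claim therefore gives
\begin{equation}\label{self-similar}
|\mathsf N(z\otimes w)-\mathsf N(w)|\le c\delta,\qquad\|z\|_p=1.
\end{equation}

If $\|x\|_p=1$, the function $\varphi(U,V)=\|T(UxV)\|$ is $1$-Lipschitz in each variable. Consequently,
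$$
\E\big(\varphi-\mathsf N(x)\big)^2=2\mathsf N(x)\big(\mathsf N(x)-\E\varphi\big)\le2\operatorname{Var}\varphi\le\frac{2C}n.
$$
Fix a finite $\delta$-net $\cN$ in the unit sphere of $S^p_k$, independently of $n$. If $n$ is large enough, Chebyshev's inequality provides $U,V\in SO(n)$ such that
$$
\big|\,\|T(U(z\otimes w)V)\|-\mathsf N(z\otimes w)\big|\le c\delta,\qquad z\in\cN.
$$
By \eqref{self-similar}, the linear map $Jz=T(U(z\otimes w)V)/\mathsf N(w)$ satisfies $|\|Jz\|-1|\le2\delta$ on $\cN$. It follows that
$$
\|J\|\le\frac{1+2\delta}{1-\delta},\qquad\|Jz\|\ge\big(1-2\delta-\delta\|J\|\big)\|z\|_p,\quad z\in S^p_k.
$$
Since $\delta$ and $k$ are arbitrary and $\bigcup_kS^p_k$ is dense in $S^p$, the proposition follows.
\end{proof}

\end{document}
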